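# Sidon sets of squares are polynomially sparse

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Let $S(N)$ be the largest size of a Sidon subset of $\{1^2,2^2,\dots,N^2\}$, that is, a subset in which $a+b=c+d$ has only trivial solutions. Alon and Erdős (1985)'s question on this quantity, listed as Erdős Problem 773, is whether $S(N)=N^{1-o(1)}$. The previous bounds that I know are the following. All references are from memory.

* Alon and Erdős proved $N^{2/3-o(1)}\le S(N)\ll N/(\log N)^{1/4}$.
* Lefmann and Thiele (1995) proved $S(N)\gg N^{2/3}$.
* Croot, Mao, Pohoata, Sheffer and Yip (2026 preprint) proved $S(N)\le N\exp(-c\log N/\log\log N)$.

These upper bounds are still $N^{1-o(1)}$. We answer the question in the negative.

**Theorem.** There is an absolute constant $c>0$ such that, for large $N$, every $A\subset\{1,\dots,N\}$ with $|A|\ge N^{1-c}$ contains $\gg |A|^4/(N\log N)^2$ quadruples of distinct elements satisfying
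$$x_1^2+x_2^2=x_3^2+x_4^2 .$$
In particular, $S(N)<N^{1-c}$.

The count is within a power of $\log N$ of that for a random set. The constant $c$ is small, and the exact exponent of $S(N)$ remains open.

**Method.** For the Heilbronn problem, Cohen, Pohoata and Zakharov, building on Roth and Guth–Solomon–Wang, prove *lower* bounds for incidences in two stages. An initial estimate from projection theory gives many incidences at a coarse scale. High–low orthogonality then shows that finer scales do not destroy them.

We apply this scheme to incidences between $A^4$ and planes lying in the quadric above.

* Nearly coprime moduli replace separated directions (§3).
* The low-frequency functions turn out to be combinations of quadratic phases (§§4–5).
* On these functions, the incidence form is almost positive semidefinite (§6).
* The large sieve replaces the projection theorem in the initial estimate (§7).

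The use of dual functions in §4 follows Peluse and Peluse–Prendiville. The Hahn–Banach argument in §5 follows Gowers.

## 2. Set-up

Write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance to $\mathbb Z$. For functions on $\mathbb Z$, put
$$\langle f,g\rangle=\tfrac1N\sum f\bar g,\qquad \|f\|_p^p=\tfrac1N\sum|f|^p,\qquad \hat f(\xi)=\tfrac1N\sum_x f(x)e(-\xi x),$$
and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. Call $f$ *bounded* if $f=O(1)$ and $f$ is supported on $|x|\ll N$.

Let $I=[-2N,2N]\cap\mathbb Z$. A *phase* is a function $1_I(x)e(\theta x^2+\beta x)$. Put $\|f\|_{\rm quad}=\sup_\chi|\langle f,\chi\rangle|$, where $\chi$ ranges over phases.

### The incidence form

Let $V=N^{1/100}$ and
$$\mathcal U=\{u=p+iq\in\mathbb Z[i]:\ \gcd(p,q)=1,\ p+q\text{ odd},\ V/2\le|u|\le V\}.$$
Then $U:=|\mathcal U|\asymp V^2$. For $v=r+is$, write $uv=L_1+iL_2$ and $\bar uv=L_3+iL_4$, so that
$$L_1=pr-qs,\quad L_2=qr+ps,\quad L_3=pr+qs,\quad L_4=ps-qr.$$
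We have $L_1^2+L_2^2=L_3^2+L_4^2$. Suppressing $u$ in the notation $L_iv$, define
$$\Lambda_u(f_1,\dots,f_4)=\frac U{N^2}\sum_{v\in\mathbb Z^2}\prod_i f_i(L_iv),\qquad \Lambda=\mathbb E_{u\in\mathcal U}\Lambda_u .$$
The substitutions $u\mapsto\bar u$ and $(u,v)\mapsto(\bar u,i\bar v)$ give
$$\Lambda(f_1,f_2,f_3,f_4)=\Lambda(f_3,f_4,f_1,f_2)=\Lambda(f_2,f_1,f_4,f_3).\tag{1}$$

For fixed $u$, the $L_i$ are primitive linear forms. Their determinants $d_{ij}=|\det(L_i,L_j)|$ are
$$d_{12}=d_{34}=p^2+q^2,\quad d_{13}=d_{24}=2|pq|,\quad d_{14}=d_{23}=|p^2-q^2|.$$
These three numbers are nonzero and pairwise coprime. Let $m_u\le V^6$ be their product. The proportion of $u$ with some $d_{ij}<\sigma V^2$ is $O(\sigma+1/V)$.

If three of the $L_iv$ are $O(N)$, then $|v|\ll N/V$. On this disc, each $L_i$ takes each value $O(N/V^2)$ times. So for functions supported on $|x|\ll N$,
$$|\Lambda_u|\ll\|f_i\|_1\prod_{j\ne i}\|f_j\|_\infty.\tag{2}$$
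The values of $L_1,L_3$ determine $pr$ and $qs$. Using the divisor bound when $rs\neq0$ gives
$$|\Lambda|\le N^{o(1)}\|f_1\|_1\|f_3\|_1\|f_2\|_\infty\|f_4\|_\infty+O(V/N)\prod_i\|f_i\|_\infty.\tag{3}$$

### Quoted results

Besides the large sieve and lattice basis reduction, we use three standard results. In each, $0<\delta<1/2$.

**(G)** (Gowers, *A new proof of Szemerédi's theorem*, §§6–7.) Let $P$ be prime, let $f:\mathbb Z_P\to\mathbb C$ satisfy $|f|\le1$, and let $H\subset\mathbb Z_P$ have $|H|\ge\delta P$. Suppose $\phi:H\to P^{-1}\mathbb Z/\mathbb Z$ satisfies $|\mathbb E_x\Delta_hf(x)e(-\phi(h)x)|\ge\delta$ on $H$. Then $\phi$ is a Freiman homomorphism of order $k$ on a subset of size at least $\delta^{O_k(1)}P$. This means that $\sum_{i\le k}\phi(h_i)$ depends only on $\sum_{i\le k}h_i$. Below, "Freiman" means of order $1000$.

**(V)** (Vinogradov's lemma.) Suppose $\|n\alpha+\beta\|\le\eta$ for at least $\delta M$ integers $n\in[1,M]$, where $\eta,1/M\le\delta^C$ and $C$ is a large absolute constant. Then $\|Q\alpha\|\le\delta^{-O(1)}\eta/M$ for some positive integer $Q\le\delta^{-O(1)}$.

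**(W)** (Weyl's inequality in several variables; see Green–Tao's erratum on polynomial nilsequences.) Let $\Pi=\sum\gamma_{\mathbf a}x^{\mathbf a}$ be a real polynomial of degree at most 4 in four variables. Suppose the sum of $e(\Pi)$ over a box in $\prod[-M_i,M_i]$ has modulus at least $\delta\prod M_i$. Then either $\min M_i\le\delta^{-O(1)}$, or some positive integer $Q\le\delta^{-O(1)}$ satisfies $\|Q\gamma_{\mathbf a}\|\le\delta^{-O(1)}\prod M_i^{-a_i}$ for all $\mathbf a\ne0$.

## 3. An arithmetic high–low estimate

Define
$$[f]_u=\sup_\zeta\Big(\sum_{j\bmod m_u}|\hat f(\zeta+j/m_u)|^2\Big)^{1/2}.$$
Equivalently, $[f]_u$ is the supremum of $|\langle f,e(\zeta\cdot)W\rangle|$ over $\zeta$ and over $m_u$-periodic functions $W$ of mean square at most 1.

**Lemma 1.** Let $\{i,j,k,l\}=\{1,2,3,4\}$, $a=d_{ij}$ and $b=d_{ik}$. Suppose $f_l(x)=e(\xi x)$ on all of $\mathbb Z$, and the other three functions are finitely supported. Then
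$$|\Lambda_u|\ll\frac{V^2}{\sqrt{ab}}\|f_j\|_2\|f_k\|_2\sup|\langle f_i,e(\zeta\cdot)W_aW_b\rangle|.$$
The supremum is over $\zeta$ and functions $W_a,W_b$ of periods $a,b$ and mean square at most 1. It is at most $[f_i]_u$.

*Proof.* Since $L_l$ is a real combination of $L_j,L_k$, we can absorb $f_l$ into $f_j,f_k$. Put $c=d_{jk}$. As the minors are coprime, $(L_i,L_j,L_k)$ maps $\mathbb Z^2$ bijectively onto the integer solutions of an equation $cx\pm by\pm az=0$. The sum over $v$ therefore equals
$$N^3\int_0^1\hat f_i(c\tau)\hat f_j(\pm b\tau)\hat f_k(\pm a\tau)\,d\tau.$$
Write $\tau=\tau_0+\alpha/a+\beta/b+\gamma/c$ modulo 1, with $0\le\tau_0<1/(abc)$. For fixed $\tau_0$, the three factors are matrices $X,Y,Z$ indexed by $(\alpha,\beta)$, $(\alpha,\gamma)$ and $(\beta,\gamma)$. The sum over $\alpha,\beta,\gamma$ is at most $\|X\|_{\rm op}\|Y\|_{\rm HS}\|Z\|_{\rm HS}$.

The operator norm is at most the stated supremum. By Parseval,
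$$\int\|Y\|_{\rm HS}^2\,d\tau_0=\frac{\|f_j\|_2^2}{bN},\qquad \int\|Z\|_{\rm HS}^2\,d\tau_0=\frac{\|f_k\|_2^2}{aN}.$$
Cauchy–Schwarz gives the bound. The last assertion follows from the Chinese remainder theorem. ∎

**Lemma 2 (high–low).** Suppose $f$ is supported on an interval $J$ of length $O(N)$, with $\|f\|_2\ll1$ and $\|\hat f\|_\infty\le\eta$. Then
$$\mathbb E_u[f]_u\le N^{o(1)}\eta^{1/12}.$$

*Proof.* If $d\mid m_u$, then some divisor $d'\ge d^{1/5}$ of $d$ divides one of $2p,\ q,\ p+q,\ p-q,\ p^2+q^2$. After fixing a suitable coordinate, each such condition leaves $N^{o(1)}$ classes modulo $d'$ for the other. So for $d\le V^6$,
$$\mathbb P_u(d\mid m_u)\le N^{o(1)}(d^{-1/5}+V^{-1})\le N^{o(1)}d^{-1/6}.$$
Summing over $d\mid m_{u'}$ gives $\mathbb E_{u,u'}\gcd(m_u,m_{u'})^{1/6}\le N^{o(1)}$.

Let $X_u$ be a coset of $m_u^{-1}\mathbb Z/\mathbb Z$ attaining $[f]_u$, and put
$$G_u(x)=1_J(x)\sum_{\xi\in X_u}\hat f(\xi)e(\xi x).$$
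Then $\langle f,G_u\rangle=[f]_u^2$ and $\|G_u\|_2\ll1$.

At most $\gcd(m_u,m_{u'})$ pairs in $X_u\times X_{u'}$ are at distance less than $1/(2m_um_{u'})$. Every other pair contributes $O(\eta^2m_um_{u'}/N)$ to $\langle G_u,G_{u'}\rangle$. Since $V^{24}<N$,
$$|\langle G_u,G_{u'}\rangle|\ll\min\{1,\eta^2\gcd(m_u,m_{u'})\}\le\eta^{1/3}\gcd(m_u,m_{u'})^{1/6}.$$
Thus $(\mathbb E_u[f]_u)^4\ll\|\mathbb E_uG_u\|_2^2\le N^{o(1)}\eta^{1/3}$. ∎

## 4. The low frequencies are quadratic phases

**Proposition 3.** There is an absolute $C$ such that the following holds for sufficiently small fixed $\varepsilon>0$ and large $N$. If $|f_i|\le1_I$ and $|\Lambda(f_1,\dots,f_4)|\ge N^{-\varepsilon}$, then $\|f_i\|_{\rm quad}\ge N^{-C\varepsilon}$ for every $i$.

In this section, $X\lessapprox Y$ means $X\le N^{O(\varepsilon)}Y$, with an absolute implied constant. A number is *large* if its modulus is $\gtrapprox1$. By (1), it suffices to treat $f_3$.

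Define the bounded *dual functions*
$$D_u(x)=\frac UN\sum_{v:L_1v=x}\ \prod_{i=2}^4f_i(L_iv),\qquad D=\mathbb E_uD_u.$$
Then $\Lambda_u=N^{-1}\sum f_1D_u$. Expanding gives, for any function $\psi$,
$$\frac1N\sum_x\psi(x)\Delta_hD_u(x)=\frac UN\sum_{k:L_1k=h}\Lambda_u(\psi,\Delta_{L_2k}f_2,\Delta_{L_3k}f_3,\Delta_{L_4k}f_4).\tag{4}$$
Only vectors $|k|\ll N/V$ contribute, and all sums over $k$ below are restricted to this disc. The analogous identity holds in each position.

### Step 1. Derivatives have large Fourier coefficients

*Claim. If the $f_i$ are any bounded functions and $\Lambda$ is large, then for each $i$, the norm $\|\widehat{\Delta_hf_i}\|_\infty$ is large for $\gtrapprox N$ values of $h$.*

For a proportion $\gtrapprox1$ of the $u$, the number $\Lambda_u$ is large and all $d_{ij}\gtrapprox V^2$. Fix such a $u$. Then $\Lambda_u(\overline{D_u},f_2,f_3,f_4)=\|D_u\|_2^2$ is large.

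Apply Cauchy–Schwarz to remove $f_4$, and use (4) in position 4 with $h=0$ and $\psi=1$. It follows that
$$\Lambda_u(\Delta_{L_1k}\overline{D_u},\Delta_{L_2k}f_2,\Delta_{L_3k}f_3,1)$$
is large for $\gtrapprox N/V^2$ vectors $k\in\ker L_4$. The corresponding values $h=L_1k$ are distinct multiples of $d_{14}$.

By Lemma 1, for each such $h$ the left side of (4) is large for some $\psi=e(\zeta\cdot)WW'$, where $W,W'$ have periods $d_{12},d_{13}$. Truncating $W,W'$ at height $T$ costs $O(1/T)$. After truncating and rescaling, we may thus assume $|W|,|W'|\le1$.

Hence the summand on the right of (4) is large for $\gtrapprox N^2/V^4$ vectors $k$ in total, all with $d_{14}\mid L_1k$.

Modulo $d_{12}$, the form $L_1$ is a multiple of $L_2$. So $W(L_1v)$ is a $d_{12}$-periodic function of $L_2v$, and can be moved to position 2. This does not increase $[\cdot]_u$. Likewise, move $W'$ to position 3. Lemma 1 now shows that $[\Delta_{L_2k}f_2]_u$ is large for all these $k$.

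Since $\gcd(d_{12},d_{14})=1$, a given value of $L_2k$ arises from $O(N/(V^2d_{14}))\lessapprox N/V^4$ of these vectors. Thus $\sum_h[\Delta_hf_2]_u\gtrapprox N$. Averaging over $u$ and applying Lemma 2 proves the claim for $i=2$. The other cases follow from (1).

### Step 2. An equation for the frequencies

Fix a prime $P\in(100N,200N)$, and let $J$ be the centred interval of $P$ integers. For $g$ supported on $J$, Fourier inversion gives
$$\|\hat g\|_\infty\ll\log N\max_{\xi\in P^{-1}\mathbb Z}|\hat g(\xi)|.$$

Since $\Lambda(\bar D,f_2,f_3,f_4)=\|D\|_2^2$ is large, Step 1 and (G) give a set $H$ of size $\gtrapprox N$ and a Freiman map $\phi$ such that $\widehat{\Delta_hD}(\phi(h))$ is large on $H$. Sum over $h$ with suitable unimodular weights $c_h$, expand $D(x+h)=\mathbb E_uD_u(x+h)$, and apply Cauchy–Schwarz in $u,x$. This gives
$$\mathbb E_u\frac1N\sum_x\Big|\sum_{h\in H}c_hD_u(x+h)e(-\phi(h)x)\Big|^2\gtrapprox N^2.$$
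Expand the square as a sum over $h,h'$, and fix $h'$ by pigeonholing. Put $S_1=H-h'$ and $\phi_1(h)=\phi(h')-\phi(h+h')$. By (4),
$$\mathbb E_u\frac U{N^2}\sum_{k:L_1k\in S_1}\big|\Lambda_u\big(e(\phi_1(L_1k)\cdot),\Delta_{L_2k}f_2,\Delta_{L_3k}f_3,\Delta_{L_4k}f_4\big)\big|\gtrapprox1.\tag{5}$$
As before, we may keep only those $u$ with all $d_{ij}\gtrapprox V^2$.

Expand each $\Delta_hf_i$ on $J$ in the characters modulo $P$. Let $g^{\rm low}_{i,h}$ consist of the $O(\eta^{-2})$ terms with $|\widehat{\Delta_hf_i}(\xi)|\ge\eta$, and let $g^{\rm high}_{i,h}$ be the rest. Both have $L^2$ norm $O(1)$. By Lemmas 1 and 2, a term of (5) with a high part in position $i$ contributes
$$\lessapprox\frac1N\sum_h\mathbb E_u[g^{\rm high}_{i,h}]_u\lessapprox\eta^{1/12},$$
with constants independent of $\eta$. Taking $\eta=N^{-C'\varepsilon}$ with $C'$ large, we may discard all high parts.

List the frequencies of each $g^{\rm low}_{i,h}$, and pigeonhole on the three positions in these lists. This gives maps $\phi_i$ on sets $S_i$, for $i=2,3,4$, with $\widehat{\Delta_hf_i}(\phi_i(h))$ large on $S_i$. It also gives a set $\mathcal E$ of $\gtrapprox N^2$ pairs $(u,k)$ such that $L_ik\in S_i$ for all $i$ and
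$$\Big|\sum_{v:\,L_2v,L_3v,L_4v\in J}e\Big(\sum_{i=1}^4\phi_i(L_ik)L_iv\Big)\Big|\gtrapprox (N/V)^2.$$
The range of $v$ is convex and has diameter $O(N/V)$. Summing geometric series along rows and columns gives
$$\|pX+qX'\|\lessapprox V/N,\qquad \|qY+pY'\|\lessapprox V/N.\tag{6}$$
Here, with each $\phi_i$ evaluated at $L_ik$,
$$X=\phi_1+\phi_3,\quad X'=\phi_2-\phi_4,\quad Y=\phi_3-\phi_1,\quad Y'=\phi_2+\phi_4.$$

We may assume that every $\phi_i$ is Freiman. Indeed, each value of $L_ik$ arises from $O(N)$ pairs, so $\gtrapprox N$ values arise from $\gtrapprox N$ pairs of $\mathcal E$ each. Apply (G) to these values and shrink $S_i$ and $\mathcal E$. Do this for $i=2,3,4$ in turn.

For a Freiman map $\phi$, write $\phi^*(h-h')=\phi(h)-\phi(h')$. This is well defined.

### Step 3. Linearity along short progressions

*Claim. Let $T\subset[-2V,2V]$ be a set of $\gtrapprox V$ integers, and let $\alpha,\gamma$ be maps into $\mathbb R/\mathbb Z$. Suppose that for each $t\in T$,*
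$$\|n\alpha(t)+t\gamma(n)\|\lessapprox V/N$$
*holds for $\gtrapprox V$ integers $|n|\le2V$. Then there are $\xi$ and an integer $1\le Q\lessapprox1$ such that $\|Q\alpha(t)-t\xi\|\lessapprox1/N$ for $\gtrapprox V$ elements of $T$.*

There are $\gtrapprox V^3$ triples $(t,n_1,n_2)$ with both $n_i$ admissible for $t$. Discarding at most half of them, we may assume $|t|,|n_1|\gtrapprox V$ and $Q:=\gcd(n_1,n_2)\lessapprox1$. Fix $n_1,n_2$ that serve $\gtrapprox V$ values of $t$.

Bézout's identity gives $Q\alpha(t)\equiv t\xi_0+\kappa(t)$ for these $t$, with $\kappa(t)$ real and $|\kappa(t)|\lessapprox V^2/N$. Fix one such value $t_0$. Eliminating $\gamma(n_1)$ gives
$$\|n_1(t_0\kappa(t)-t\kappa(t_0))\|\lessapprox V^2/N.$$
The number inside has modulus $\lessapprox V^4/N$, hence less than $1/2$. So the displayed bound holds for its modulus, and $|\kappa(t)-t\kappa(t_0)/t_0|\lessapprox1/N$. This proves the claim.

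For $\gtrapprox(N/V)^2$ vectors $k=(r,s)$, the set $E=\{u:(u,k)\in\mathcal E\}$ has size $\gtrapprox V^2$. Fix such a $k$. Since $L_ik$ is linear in $u$, the maps $X,X',Y,Y'$ are Freiman on $E$.

By Cauchy–Schwarz, $|E\cap(E-(t,0))|\gtrapprox V^2$ for $\gtrapprox V$ integers $t$. Each of these intersections has $\gtrapprox V$ differences of the form $(n,0)$, and $\gtrapprox V$ of the form $(0,n)$. Taking second differences of (6) over the resulting parallelograms gives, respectively,
$$\|nX^*(t,0)+tX^*(n,0)\|\lessapprox V/N,\qquad \|nY^*(t,0)+tY'^*(0,n)\|\lessapprox V/N.$$
Apply the claim to the first relation. Then apply it to the second relation on the surviving values of $t$. Note that $X^*(t,0)+Y^*(t,0)=2\phi_3^*(tr)$.

Now pigeonhole the resulting multiplier over $k$, and choose one $s$ for each $r$. Put $R=N/V$. We obtain an integer $1\le Q\lessapprox1$ and a set $\mathcal R$ of $\gtrapprox R$ integers of size $O(R)$ with the following property. For each $r\in\mathcal R$, there are a real number $\psi(r)$ and a set $T_r\subset[-2V,2V]$ of size $\gtrapprox V$ such that
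$$tr\in S_3-S_3,\qquad \|Q\phi_3^*(tr)-t\psi(r)\|\lessapprox1/N\qquad(t\in T_r).\tag{7}$$

### Step 4. Global linearity

Put $j=400$. Choose $\mathbf r\in\mathcal R^j$ such that the lattice $\mathcal L=\{\mathbf t\in\mathbb Z^j:\mathbf t\cdot\mathbf r=0\}$ satisfies two conditions:

* it has no nonzero vector of length at most $|\mathcal R|^{1/j}/6$;
* its covolume $|\mathbf r|/\gcd(\mathbf r)$ is $\gtrapprox R$.

Such a tuple exists. A given nonzero relation holds for at most $|\mathcal R|^{j-1}$ tuples, so the first condition fails for a proportion at most $2^{-j}$. At least half of all tuples have $|r_1|\gtrapprox R$ and $\gcd(r_1,r_2)\lessapprox1$, which gives the second.

Take a reduced basis $b_1,\dots,b_{j-1}$, so that $\prod|b_i|\asymp\operatorname{covol}\mathcal L\ll R$. Its dual basis satisfies $|b_i^*|\ll1/|b_i|$. All $|b_i|\gtrapprox R^{1/j}$, and therefore all $|b_i|\lessapprox R^{2/j}\le V^{1/2}$.

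Put $\mathbf T=\prod_iT_{r_i}$ and $\boldsymbol\psi=(\psi(r_i))_i$. Let $b$ be a basis vector. Averaging over $\mathbf y\in[-3V,3V]^j\cap\mathbb Z^j$, we find $\mathbf y$ such that $\mathbf t=\mathbf y+nb$ lies in $\mathbf T$ for $\gtrapprox V/|b|$ integers $n\in[1,V/|b|]$.

For these $n$, the sum $\sum t_ir_i$ is constant. By the Freiman property, so is $\sum\phi_3^*(t_ir_i)$. Thus (7) and (V) give
$$\|Q'b\cdot\boldsymbol\psi\|\lessapprox |b|/(VN)$$
for some integer $1\le Q'\lessapprox1$. Taking a product, we may use the same $Q'$ for every basis vector.

Using the dual basis, choose $\boldsymbol\kappa\in\mathbb R^j$ with $|\boldsymbol\kappa|\lessapprox1/(VN)$ such that $\mathbf t\cdot(Q'\boldsymbol\psi-\boldsymbol\kappa)\in\mathbb Z$ for all $\mathbf t\in\mathcal L$. Modulo 1, this linear form on $\mathbb Z^j$ factors through $\mathbf t\cdot\mathbf r$. It therefore equals $\theta_0\,\mathbf t\cdot\mathbf r$ for some real $\theta_0$. By (7),
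$$\Big\|QQ'\sum_i\phi_3^*(t_ir_i)-\theta_0\,\mathbf t\cdot\mathbf r\Big\|\lessapprox1/N\qquad(\mathbf t\in\mathbf T).\tag{8}$$

A coset of $\mathcal L$ contains $O(\prod_i V/|b_i|)\lessapprox V^{j-1}/R$ points of $\mathbf T$. So $Z=\{\mathbf t\cdot\mathbf r:\mathbf t\in\mathbf T\}$ consists of $\gtrapprox N$ integers of size $O(N)$. Some translate of $Z$ therefore meets $S_3$ in a set $S'$ of size $\gtrapprox N$.

For $h,h'\in S'$ we have $h-h'\in Z-Z$. The Freiman property, of order $2j+1$, and (8) give
$$\|QQ'(\phi_3(h)-\phi_3(h'))-\theta_0(h-h')\|\lessapprox1/N.$$
Put $\theta=\theta_0/(QQ')$. On $S'$, the values $\phi_3(h)-\theta h$ lie in $\lessapprox1$ arcs of length $\lessapprox1/N$. Each $\widehat{\Delta_hf_3}$ is $O(N)$-Lipschitz. Subdividing the arcs and pigeonholing, we find $\beta$ such that $\widehat{\Delta_hf_3}(\theta h+\beta)$ is large for $\gtrapprox N$ values of $h$.

Finally, let $F(x)=f_3(x)e(-\theta x^2/2)$. By Parseval,
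$$N\lessapprox\sum_h|\widehat{\Delta_hF}(\beta)|^2=N^2\int_0^1|\hat F(\xi)|^2|\hat F(\xi-\beta)|^2d\xi\ll N\|\hat F\|_\infty^2.$$
So $\|f_3\|_{\rm quad}$ is large. This proves Proposition 3. ∎

## 5. Removing the high part

Say that $g$ has *complexity at most $M$* if it is a linear combination of phases whose coefficients have absolute sum at most $M$. In that case $|g|\le M1_I$.

**Lemma 4.** Let $\delta=N^{-\varepsilon}$, with $\varepsilon>0$ fixed and sufficiently small, and let $N$ be large. For real $f$ with $|f|\le1_I$, there is a real $g$ of complexity at most $\delta^{-O(1)}$ such that
$$|\Lambda(f-g,b,b',b'')|\le\delta,\qquad |\Lambda(f,b,f,b')-\Lambda(g,b,g,b')|\le\delta$$
for all real $b,b',b''$ bounded in modulus by $1_I$.

*Proof.* Put $\eta=\delta^3$. Let $\mathcal D$ be the set of dual functions $D$ formed from such triples and restricted to $I$. By Proposition 3, every $D\in\mathcal D$ and every function $F$ on $I$ satisfy
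$$|\langle F,D\rangle|\le\eta^2\|F\|_\infty+\eta^{-O(1)}\|F\|_{\rm quad}.$$
The right side is the support function of the compact convex set of sums $E+G$, where $\|E\|_1\le\eta^2$ and $G$ has complexity at most $\eta^{-O(1)}$. By Hahn–Banach, $D$ lies in this set. Taking real parts, we may assume $E$ and $G$ are real.

Start with $\rho=f$. Whenever $|\langle\rho,D\rangle|>\eta$ for some $D\in\mathcal D$, subtract $\pm c_1\eta D$ from $\rho$. For a small constant $c_1$ and the right sign, this decreases $\|\rho\|_2^2$ by $\gg\eta^2$. So the process stops after $O(\eta^{-2})$ steps.

Approximating each subtracted $D$ as above gives $f=g+E+\rho$. Here $g$ has complexity at most $\eta^{-O(1)}$, and
$$\|E\|_1\ll\eta,\qquad\|\rho\|_2\ll1,\qquad\sup_{D\in\mathcal D}|\langle\rho,D\rangle|\le\eta.$$
All three functions have sup norm at most $\eta^{-O(1)}$.

Put $d=f-g$. By (2), $\Lambda(d,b,b',b'')\ll\eta$, which proves the first estimate. The difference in the second estimate equals
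$$\Lambda(d,b,f,b')+\Lambda(f,b,d,b')-\Lambda(d,b,d,b').$$
The first two terms are $O(\eta)$, using (1). In the last term, split the second $d$ into $\rho1_{|\rho|\le\eta^{-1/2}}$ and a remainder of $L^1$ norm $O(\eta^{1/2})$. The first piece contributes $O(\eta^{1/2})$. The remainder contributes at most $N^{o(1)}\eta^{1/2}$ by (3). The total is less than $\delta$. ∎

## 6. Positivity of the low part

For functions on $\mathbb Z[i]$, define the Hermitian form
$$B(F,F')=N^{-2}\sum_{u\in\mathcal U}\sum_vF(uv)\overline{F'(\bar uv)}.$$
Let $\Omega=\mathcal U\times\{v:0<|v|\le6N/V\}$, so that $|\Omega|\asymp N^2$.

**Proposition 5.** There is an absolute $c_0>0$ with the following property. To each product of phases $F(x+iy)=\chi_1(x)\chi_2(y)$ one can assign a function $\widetilde F$ on $\Omega$, with $|\widetilde F|\le1$, such that for any two such products
$$B(F,F')=N^{-2}\sum_\Omega\widetilde F\,\overline{\widetilde F'}+O(N^{-c_0}).$$

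*Proof.* **A local model.** Let $\mu$ be the product of the following distributions of $(u,v)$, with $u$ and $v$ independent in each.

* At infinity, $u$ is uniform in $1/2\le|u|\le1$, and $v$ is uniform in $|v|\le6$.
* At a prime $\ell$, both are Haar distributed in $\mathbb Z_\ell\otimes\mathbb Z[i]$, with $u$ conditioned on $\ell\nmid u$. For $\ell=2$, the condition is $(1+i)\nmid u$.

Put $w=uv$, $w'=\bar uv$ and $n=w\bar w$. At each place we partition the values of $w$ into classes on which $n$ is constant. We do this so that $w,w'$ lie in the same class and are *independent and identically distributed given that class*.

At infinity, the classes are circles centred at 0. The arguments $\arg v\pm\arg u$ are independent and uniform.

If $\ell=2$ or $\ell\equiv3\pmod4$, then $u$ is a Haar-distributed unit. So $w$ is Haar distributed and independent of $\bar u/u$, which is uniform on a compact group. Take the orbits of this group as the classes.

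If $\ell\equiv1\pmod4$, the ring is $\mathbb Z_\ell^2$, with conjugation exchanging the coordinates. Thus $w=(u_1v_1,u_2v_2)$ and $w'=(u_2v_1,u_1v_2)$. Take the level sets of $n\neq0$ as the classes.

The valuations $(a,b,c,d)$ of $(u_1,u_2,v_1,v_2)$ satisfy $\min(a,b)=0$. They have probability proportional to $\ell^{-t}$, where $t=a+b+c+d$ is the valuation of $n$. For given $t$, the map to $(a+c,b+c)$ is a bijection onto $\{0,\dots,t\}^2$. The unit parts of $w_1,w_1',n$ are independent, uniform, and independent of the valuations. So given $n$, the points $w,w'$ are independent copies of
$$(\ell^jz,\ n\ell^{-j}z^{-1}),\tag{9}$$
where $j$ is uniform in $\{0,\dots,t\}$ and $z$ is a uniform unit.

Let $\mathcal A$ denote averaging over the classes at all places. For functions $M,M'$ of modulus at most 1, put
$$Z=M(w)\overline{M'(w')}-\mathcal AM(w)\,\overline{\mathcal AM'(w)}.$$
Conditional independence gives, for every $\Phi\in L^\infty$,
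$$\int Z\,\Phi(n)\,d\mu=0.\tag{10}$$

**Comparison with integers.** A *test function of size $K$* on $\Omega$ is a product of a $K$-Lipschitz function of $(u/V,vV/N)$ and a function of $(u,v)$ modulo an integer at most $K$. Both factors have modulus at most 1. Such a function $\Theta$ also makes sense in the model. For $K\geq2$ at most a sufficiently small power of $N$, we have two facts.

(i) $\mathbb E_\Omega\Theta=\int\Theta\,d\mu+O(K^{O(1)}V^{-1/2})$.

(ii) Suppose $|\mathbb E_\Omega\Theta\,e(\Pi)|\ge1/K$, where $\deg\Pi\le4$. Then some positive integer $Q\le K^{O(1)}$ satisfies $\|Q\gamma\|\le K^{O(1)}N^{-a}$ for each coefficient $\gamma$ of bidegree $(a,a)$ in $(u,v)$, where $a=1,2$.

For (i), detect $\gcd(p,q)=1$ by Möbius inversion and count lattice points in residue classes. For (ii), truncate the Möbius sum at $K^{O(1)}$. Cut the domain into $K^{O(1)}$ boxes on which the Lipschitz factor is nearly constant, discarding boundary boxes. Expand the congruence conditions in additive characters, which changes only the linear terms of $\Pi$. Then apply (W).

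**Definition of $\widetilde F$.** Let $K=N^{c_0}$, with $c_0$ sufficiently small. Replace the cutoff $1_I(x)$ in each phase by a $K$-Lipschitz function of $x/N$, supported in $I$ and differing from $1_I$ at $O(N/K)$ points. By (2), this changes $B$ by $O(1/K)$.

Let $\theta_i,\beta_i$, for $1\le i\le4$, be the coefficients of the phases in $F,F'$. In the polynomial arising in $B(F,F')$, the coefficients of $p^2r^2,\ p^2s^2,\ pqrs$ are
$$\theta_1-\theta_3,\qquad\theta_2-\theta_4,\qquad2(-\theta_1+\theta_2-\theta_3+\theta_4).$$
The bilinear coefficients are $\pm\beta_1-\beta_3$ and $\beta_2\pm\beta_4$. Their integer combinations include $4(\theta_2-\theta_1)$, $2\beta_1$ and $2\beta_2$. By (ii), if $|B(F,F')|\ge1/K$ for some $F'$, then
$$F(w)=e(\theta_1|w|^2)M(w).\tag{11}$$
Here $M$ is a $K^{O(1)}$-Lipschitz function of $w/N$ times a function of period at most $K^{O(1)}$, both of modulus at most 1.

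For such $F$, fix a representation (11) and set
$$\widetilde F(u,v)=e(\theta_1|uv|^2)\,\mathcal AM(uv).$$
For all other $F$, set $\widetilde F=0$. Pairs involving one of these satisfy the proposition trivially.

**The remaining pairs.** Let $M,M'$ come from (11), with $Z$ as above. It suffices to prove
$$\mathbb E_\Omega\,e(\vartheta n)Z\ll1/K\qquad\text{for every }\vartheta\in\mathbb R.\tag{12}$$
Let $Q\le K^{O(1)}$ be a common period, and let $d(n)=\prod_{\ell\mid Q}\ell^{v_\ell(n)}$. The description of the model gives $\mu(v_\ell(n)=t)\ll(t+1)^2\ell^{-t}$. Hence
$$\int d(n)^{1/2}d\mu\le O(1)^{\omega(Q)}=N^{o(1)},$$
and so $\mu(d(n)>K^3)\ll1/K$. The event $d(n)=d$ is periodic modulo $dQ$. Applying (i) to each $d\le K^3$ gives the same tail bound on $\Omega$.

Fix $d\le K^3$ and put $Z_d=Z1_{d(n)=d}$. This is a difference of two test functions of size $K^{O(1)}$. Indeed, averaging over circles preserves Lipschitz constants, and averaging over unit orbits preserves periods. Also, when $d(n)=d$, the reduction of (9) modulo $Q$ depends only on $n$ modulo $dQ$.

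Suppose that $|\mathbb E_\Omega e(\vartheta n)Z_d|>K^{-4}$. The coefficient of $p^2r^2$ in $\vartheta n$ is $\vartheta$. So (ii) gives $\vartheta=a/Q'+O(K^{O(1)}N^{-2})$ with $Q'\le K^{O(1)}$. Then $e(\vartheta n)$ is itself a test function of size $K^{O(1)}$, depending only on the local norms. By (i) and (10), the average is $O(K^{O(1)}V^{-1/2})$. This is a contradiction for small $c_0$.

Summing over $d\le K^3$ proves (12). ∎

## 7. The initial estimate and the proof of the theorem

Let $f=1_A$ and $\alpha=|A|/N\ge N^{-c}$, where $c$ is sufficiently small.

**Lemma 6.** $\Lambda(f,f,1_I,1_I)\gg\alpha^2/\log N$.

*Proof.* If $L_1,L_2\in A$, then automatically $L_3,L_4\in I$. So the left side equals
$$N^{-2}\sum_{u\in\mathcal U}\#\{(x,y)\in A^2:u\mid x+iy\}.$$
There are $\gg V^2/\log N$ primes $\ell\equiv1\pmod 4$ in $[V^2/4,V^2]$, and each is the norm of some $u\in\mathcal U$. For this $u$, divisibility means $x+\iota y\equiv0\pmod\ell$, where $\iota^2\equiv-1$. The number of such pairs is
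$$\frac{N^2}\ell\sum_{a\bmod\ell}\hat f(a/\ell)\hat f(\iota a/\ell)\ \ge\ \frac{N^2}{V^2}\Big(\alpha^2-\sum_{a\ne0}|\hat f(a/\ell)|^2\Big).$$
The large sieve gives
$$\sum_\ell\sum_{a\ne0}|\hat f(a/\ell)|^2\le(N+V^4)|A|/N^2\le2\alpha.$$
Sum over $\ell$ and use $\alpha\ge1/V$. ∎

**Proof of the theorem.** Put $\delta=N^{-5c}$. Apply Lemma 4 to $f$ with accuracy $\delta$, obtaining $g$ of complexity at most $M=\delta^{-O(1)}$. Apply it again with accuracy $\delta/M^2$, obtaining $g'$ of complexity at most $\delta^{-O(1)}$. Using (1) and $|g|\le M$, we get
$$\Lambda(f,f,f,f)=\Lambda(g,f,g,f)+O(\delta)=\Lambda(g,g',g,g')+O(\delta),$$
$$\Lambda(f,f,1_I,1_I)=\Lambda(g,g',1_I,1_I)+O(\delta).$$

Expand the real function $g(x)g'(y)$ as $\sum_ja_jF_j$, where the $F_j$ are products of phases and $\sum|a_j|\le\delta^{-O(1)}$. Put $X=\sum_ja_j\widetilde F_j$, and let $Y$ be the function assigned to $1_I(x)1_I(y)$. Give functions on $\Omega$ the inner product $N^{-2}\sum_\Omega$, so that $\|Y\|\ll1$.

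For small $c$ we have $\delta^{-O(1)}N^{-c_0}\le\delta$. Proposition 5 therefore gives
$$\Lambda(f,f,f,f)=\|X\|^2+O(\delta),\qquad \Lambda(f,f,1_I,1_I)=\langle X,Y\rangle+O(\delta).$$
By Lemma 6 and Cauchy–Schwarz, $\|X\|\gg\alpha^2/\log N$. Since $\delta=o(\alpha^4/\log^2N)$,
$$\Lambda(f,f,f,f)\gg\frac{\alpha^4}{\log^2N}.$$

Thus $\gg\alpha^4N^2/\log^2N$ pairs $(u,v)$ give solutions in $A^4$. If two coordinates coincide, then $v$ lies on one of six lines depending on $u$. This accounts for only $O(NV)$ pairs, which is negligible.

Finally, a solution determines $u/\bar u$. Since $u$ is primitive, it determines $(u,v)$ up to sign. Hence $A$ contains $\gg|A|^4/(N\log N)^2$ solutions in distinct elements. In particular, $\{x^2:x\in A\}$ is not a Sidon set. ∎
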